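\documentclass[oneside]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\id}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[From diffusion to localisation in the PAM]{A sharp transition from diffusion to localisation in the parabolic Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic Anderson model on $\Z^d$, $d\ge5$, with a weak i.i.d.\ potential $\beta\xi$. The law of $\xi$ may be Gaussian, bounded, or Weibull with any parameter other than $d/2$. We prove that, as $\beta\to0$, localisation sets in abruptly at a random time $T_\beta$. Until time $(1-o(1))T_\beta$, the solution is asymptotically a deterministic multiple of the heat kernel. At time $\vartheta T_\beta$, for any $\vartheta>1$, it is carried by a single island of polylogarithmic size. The time $T_\beta$ is exponentially large in a power of $1/\beta$. We find the exact rate, and show that the rescaled time has a universal limit law with tail $e^{-x^d}$.

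The main step is the construction of an extended ground state on exponentially large scales. It also yields Anderson localisation up to an exponentially small distance from the renormalised band edge.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The parabolic Anderson model}
Let $\{\xi(x)\}_{x\in\Z^d}$ be i.i.d.\ and let $\beta>0$. The \emph{parabolic Anderson model} (PAM) is the equation
\[
\partial_tu(t,x)=(\Delta+\beta\xi)u(t,x),\qquad u(0,\cdot)=\id_{\{0\}},
\]
where $\Delta f(x):=\sum_{y\sim x}(f(y)-f(x))$. For the potentials below it has a unique non-negative solution, given by the Feynman--Kac formula \cite{GM}. Write $U(t):=\sum_xu(t,x)$ for the total mass and $p_t$ for the heat kernel, which is the solution when $\beta=0$. Put $V:=\beta\xi$ and $H:=\Delta+V$.

\subsection{Localisation and diffusion}
For fixed $\beta$ and $t\to\infty$ the disorder dominates. With high probability the mass gathers at one site for Pareto potentials \cite{KLMS} and for Weibull potentials, the latter by Sidorova and Twarowski \cite{ST} for parameter $\gamma<2$ and by Fiodorov and Muirhead \cite{FM} for all $\gamma$. It gathers on one island for double-exponential tails \cite{BKS} and for Bernoulli obstacles \cite{DX}. See \cite{Ko,Sz} for background.

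These theorems describe the final state. They do not say when localisation begins, or how it takes over from diffusion. This question has a precise meaning for small $\beta$, or equivalently for a large diffusion constant.

Two kinds of partial answer are known. Homogenisation results show that the potential averages out on time scales such as $\beta^{-1}$ \cite{BFK} and, in the continuum, $\beta^{-2}$ \cite{Bal}. On exponential scales, large deviation methods give the leading order of the growth rate. In particular, Merkl and W\"uthrich \cite{MW1,MW2} found that in dimensions $d\ge4$ the principal eigenvalue in a scaled Poissonian potential has a phase transition; see \cite{KS} for annealed results on the lattice. Leading order asymptotics are far too coarse to decide whether the solution is diffusive, since for this the top of the spectrum must be resolved to within $1/t$. To our knowledge, diffusive behaviour in $d\ge5$ has not been proved beyond times polynomial in $1/\beta$.

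We prove that in these dimensions diffusion persists right up to the moment of localisation, and we identify that moment.

\subsection{Main results}
Throughout, $d\ge5$. The law of $\xi(0)$ is fixed, non-degenerate and, without loss of generality, centred. We assume one of the following.
\begin{enumerate}
\item[(H)] For some $\gamma\in(0,d/2)$, both $-\log\PP(\xi(0)>x)$ and $-\log\PP(|\xi(0)|>x)$ are asymptotic to $x^\gamma$ as $x\to\infty$.
\item[(L)] For some $\gamma>d/2$, we have $\EE\exp|\xi(0)|^\gamma<\infty$.
\end{enumerate}
Up to centring and scaling, this covers the Gaussian law, all bounded laws, and the Weibull laws of parameter different from $d/2$.

Say that a bounded, compactly supported $F\ge0$, on $\Z^d$ or on $\R^d$, \emph{binds} if $\Delta+F$ has positive spectrum. In case (L), let $I$ be the Cram\'er rate function of $\xi(0)$. Define $\mu:=\min\{\gamma,d/2\}$ and
\[
S:=\begin{cases}
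\inf\big\{\sum_xF(x)^\gamma: F\text{ binds on }\Z^d\big\}&\text{in case (H)},\\[2pt]
\inf\big\{\int I(F(x))\,dx: F\text{ binds on }\R^d\big\}&\text{in case (L)}.
\end{cases}
\]
Then $0<S<\infty$, because binding forces $\|F\|_{d/2}\ge c$ by the Sobolev inequality, and because in case (L)
\begin{equation}\label{eq:I}
I(v)\ge c\max\{v^2,|v|^\gamma\}.
\end{equation}

Let $|\cdot|$ be the Euclidean norm, let $B(x,r)$ be the lattice cube of centre $x$ and radius $r$, and let $g_d:=\int_0^\infty p_t(0)\,dt$. We write \emph{whp} for `with probability tending to one as $\beta\to0$'. The \emph{transition time} is
\[
T_\beta:=\inf\big\{t\ge0:\|u(t,\cdot)/U(t)-p_t\|_1\ge1\big\}.
\]

\begin{theorem}[Sharp transition]\label{thm:1}
There are deterministic numbers $E_\beta\sim g_d\operatorname{Var}(\xi(0))\beta^2$ such that, as $\beta\to0$:
\begin{enumerate}[(a)]
\item (Diffusion) For each $\vartheta\in(0,1)$,
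\[
\sup_{t\le\vartheta T_\beta}\big\|e^{-E_\beta t}u(t,\cdot)-p_t\big\|_1\to0\qquad\text{in probability}.
\]
\item (Localisation) For each $\vartheta>1$ there is a random site $Z$, satisfying $\beta^{12d^2}T_\beta\le|Z|\le T_\beta$ whp, such that
\[
\sum_{x\in B(Z,\beta^{-12d^2})}\frac{u(\vartheta T_\beta,x)}{U(\vartheta T_\beta)}\to1\qquad\text{in probability}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Description of the transition time]\label{thm:2}
There are deterministic times $t_\beta$ such that, as $\beta\to0$,
\[
\log t_\beta\sim\frac Sd\,\beta^{-\mu}\qquad\text{and}\qquad\PP(T_\beta>xt_\beta)\to e^{-x^d}\quad\text{for all }x>0.
\]
\end{theorem}

The energy $E_\beta$ is the upper edge of the free band, as shifted by the disorder (see Remark~\ref{rem:edge}). Above it lies the Lifshitz tail, and we obtain localisation in essentially all of this tail.

\begin{theorem}[Anderson localisation up to the band edge]\label{thm:3}
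Suppose in addition that $\xi(0)$ has a bounded density. For small $\beta$ there are $C_\beta,c_\beta>0$ such that
\[
\EE\big|(H-E-i0)^{-1}(x,y)\big|^{1/4}\le C_\beta e^{-c_\beta|x-y|}\qquad\text{for all }E\ge E_\beta+e^{-S\beta^{-\mu}/(8d)}.
\]
Hence, almost surely, the spectrum of $H$ in this half-line is pure point, with exponentially decaying eigenfunctions.
\end{theorem}

The earlier weak-disorder results \cite{Ai,Kl,El} stop at a distance from the edge which is a power of $\beta$.

\begin{remark}
If $\gamma\le1$ then $S=g_d^{-\gamma}$. If $1<\gamma<d/2$ then $S^{1/\gamma}=\inf_f\|\nabla f\|_2^2/\|f\|^2_{2\gamma/(\gamma-1)}$, by H\"older duality. For a standard Gaussian potential this gives
\[
\log t_\beta\sim\frac1{2d\beta^2}\inf_f\frac{\|\nabla f\|_2^4}{\|f\|_4^4}.
\]
In case (L) the scale $\beta^{-d/2}$ is the one found in \cite{MW1,MW2}.
\end{remark}

\begin{remark}\label{rem:int}
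The intuition is as follows. Rare regions of the potential carry a bound state. Suppose that one lies at $z$ and has eigenvalue $E_\beta+e_z$. It decays at rate $\sqrt{e_z}$, so its contribution to $U(t)$, relative to that of the diffusing mass, is about $\exp\{te_z-\sqrt{e_z}|z|\}$. This switches from negligible to dominant at time $|z|/\sqrt{e_z}$, and $T_\beta$ is the first such time. The law in Theorem~\ref{thm:2} is the one familiar from the Kolmogorov--Johnson--Mehl--Avrami theory of nucleation.
\end{remark}

\begin{remark}
We need $d\ge5$ so that the Green's function is square summable. For $d\le3$ one expects a gradual crossover at times of order $\beta^{-4/(4-d)}$ instead. We do not treat the borderline cases $d=4$ and $\gamma=d/2$, nor times much larger than $T_\beta$. The exponent $12d^2$ is not optimised.
\end{remark}

Section~\ref{sec:outline} reduces Theorems~\ref{thm:1} and~\ref{thm:2} to an auxiliary theorem. Section~\ref{sec:prelim} contains local estimates. Section~\ref{sec:ground} constructs the ground state and proves Theorem~\ref{thm:3}. Section~\ref{sec:pp} studies the point process of bound states, and Section~\ref{sec:complete} finishes the proof of the auxiliary theorem.

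\section{Outline of the Proof}\label{sec:outline}

\subsection{A flat ground state and sparse defects}
Set
\[
L:=\exp\{S\beta^{-\mu}/d\},\qquad R:=\beta^{-d},\qquad n:=\lfloor L^{3/4}\rfloor,\qquad N:=2n+1,
\]
and note that $\log L=o(R)$ and $R=L^{o(1)}$. Fix $0<\delta\le1/(100d)$. Constants $C,c,K>0$ may depend on $d$, $\delta$ and the law of $\xi$. All terms $o(\cdot)$ are deterministic and uniform in the remaining variables.

We call a site a \emph{defect} if the large deviation cost of the nearby potential is nearly enough to pay for a bound state. The central claim is that, on a torus of side $N$ without defects, $H$ has an approximate ground state $\phi$ which is bounded above and below, and close to one at most sites.

To prove this we follow the function $(E-H)^{-1}1$, the landscape function of \cite{FMa}, as $E$ decreases. As long as it is comparable to a constant, the Green's function is at most $C|x-y|^{2-d}$. This bound is square summable, so local averages of the landscape function are strongly concentrated. By translation invariance they all concentrate at the same value, which restores the hypothesis. No expansion in $\beta$ is used. The scheme resembles the bootstrap of the bubble diagram in the lace expansion \cite{Sl}, and the use of resolvent concentration in \cite{BDH}.

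Defects are then compared through a penalisation functional, as in \cite{KLMS,FM,BKS}, with the cost of travel measured by resolvent decay, as in \cite{Sz}. The outcome is the following.

\begin{theorem}[Auxiliary theorem]\label{thm:aux}
There are deterministic $E_\beta\sim g_d\operatorname{Var}(\xi(0))\beta^2$ and $\tau\in[L^{1-\delta-o(1)},L^{1+o(1)}]$, a random finite set $\cD\subset\Z^d$, and random numbers $e_z\in[L^{-8\delta},1]$, $z\in\cD$, with the following properties. Put
\[
T_z:=|z|/\sqrt{e_z},\qquad T^*:=\min_{z\in\cD}T_z,\qquad\Psi_t(z):=e_z(t-T_z),
\]
and fix $A>0$.
\begin{enumerate}[(a)]
\item (Nucleation times) $\PP(T^*>x\tau)\to e^{-x^d}$ for all $x>0$. Whp, $|\cD|\le L^{2d\delta}$, and every $z\in\cD$ has $|z|\ge L^{1-2\delta}$ and $e_z=o(1)$.
\item (Gap) Fix $\vartheta>1$ and $\eta>0$. With probability at least $1-C_{A,\vartheta}\,\eta-o(1)$, all distinct $z,z'\in\cD$ with $T_z,T_{z'}\le A\tau$ satisfy
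\[
|\Psi_{\vartheta T^*}(z)-\Psi_{\vartheta T^*}(z')|>\eta\tau\max\{e_z,e_{z'}\}.
\]
\item (Binding energies) Whp, $e_z\ge R^{-22d}$ whenever $T_z\le A\tau$.
\item (Decomposition) Whp, $u=u_\circ+\sum_{z\in\cD}u_z$ with non-negative terms such that, uniformly in $t\le A\tau$ and $z\in\cD$:
\begin{enumerate}[(i)]
\item $\|e^{-E_\beta t}u_\circ(t,\cdot)-p_t\|_1=o(1)$;
\item $\log\|u_z(t,\cdot)\|_1\le E_\beta t+\Psi_t(z)+o(1)e_z(t+T_z)$;
\item if $T_z\le t$, then $\log U(t)\ge E_\beta t+\Psi_t(z)-o(1)e_zt$;
\item if $T_z\le t$, then a proportion $1-o(1)$ of the mass of $u_z(t,\cdot)$ lies in $B(z,R^2e_z^{-1/2})$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorems~\ref{thm:1} and~\ref{thm:2} subject to Theorem~\ref{thm:aux}}
By (a), $T^*/\tau$ is tight in $(0,\infty)$, and whp $e_zT_z\ge L^{1-6\delta}$ for all $z\in\cD$. So for any fixed $\vartheta<1$, part (d)(ii) gives
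\begin{equation}\label{eq:late}
\sum_{z:\,t\le\vartheta T_z}\|u_z(t,\cdot)\|_1=o(e^{E_\beta t}).
\end{equation}
Together with (d)(i), this proves Theorem~\ref{thm:1}(a) with $T^*$ in place of $T_\beta$. In particular $T_\beta\ge\vartheta T^*$ whp.

Now fix $\vartheta>1$. Choose $A$ large and then $\eta$ small. With probability as close to one as we wish, $\eta\tau\le T^*\le A\tau/(3\vartheta)$ and the gap in (b) holds. Let $Z$ maximise $\Psi_{\vartheta T^*}$ among the sites with $T_z\le A\tau$. The site attaining $T^*$ has $\Psi_{\vartheta T^*}(z)\ge(\vartheta-1)\eta\tau e_z$. Whether or not this site is $Z$, it follows that $\Psi_{\vartheta T^*}(Z)\ge\min\{1,\vartheta-1\}\eta\tau e_Z$.

Let $t=(1+o(1))\vartheta T^*$. Then $T_Z\le t$. Since $\tau e_Z\ge L^{1/2}$, part (d)(iii) shows that $u_\circ$ is negligible compared with $U(t)$. By \eqref{eq:late}, so are the terms with $T_z>A\tau$. By the gap and (d)(ii)--(iii), each remaining $z\ne Z$ has
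\[
\|u_z(t,\cdot)\|_1\le e^{-\eta\tau e_Z/2}U(t).
\]
Thus $u_Z$ carries a proportion $1-o(1)$ of the mass. By (c) and (d)(iv), so does $B(Z,R^{12d})$.

The heat kernel gives mass $o(1)$ to this cube, so $T_\beta\le\vartheta T^*$ whp. Hence $T_\beta/T^*\to1$ in probability, and we may replace $T^*$ by $T_\beta$ in both conclusions. The bounds on $|Z|=\sqrt{e_Z}\,T_Z$ follow from (a), (c) and $T^*\le T_Z\le t$. This proves Theorem~\ref{thm:1}, and the limit law in Theorem~\ref{thm:2} with $t_\beta:=\tau$.

Finally, $T_\beta$ does not depend on $\delta$. By the limit law, the values of $\tau$ for any two choices of $\delta$ are asymptotically equal. Since $\delta$ can be arbitrarily small, $\tau=L^{1+o(1)}$. \qed

\section{Preliminaries}\label{sec:prelim}

\subsection{Two spectral estimates}
For a finite set $\Lambda$, let $H_\Lambda$ be the Dirichlet restriction of $H$ and $\lambda(\Lambda)$ its top eigenvalue. Let $X$ be the walk with generator $\Delta$, with law $\bP_x$. We abbreviate $\int_0^tV(X_r)\,dr$ to $\int_0^tV$.

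We use the IMS localisation formula in the following form. Let $Q_j$ be the cubes of radius $r\ge10$ centred on $\lfloor r/2\rfloor\Z^d$. There are functions $\rho_j$ supported in $Q_j$, with $\sum_j\rho_j^2=1$, such that for every potential and every $\Lambda$,
\begin{equation}\label{eq:ims}
H_\Lambda\le Cr^{-2}+\sum_j\lambda(\Lambda\cap Q_j)\rho_j^2.
\end{equation}
For $\theta:\Z^d\to\R$ put $\Gamma_\theta(x):=\sum_{y\sim x}(\cosh(\theta(y)-\theta(x))-1)$.

\begin{lemma}[Combes--Thomas estimate]\label{lem:ct}
If $H_\Lambda+\Gamma_\theta\le E-\eta$ with $\eta>0$, then
\[
0\le(E-H_\Lambda)^{-1}(x,y)\le\eta^{-1}e^{-|\theta(x)-\theta(y)|}.
\]
Suppose also that $|\nabla\theta|\le1$, and let $\sigma$ be the exit time from $\Lambda$. Then, for $x\in\Lambda$ and $D\subset\Lambda^c$,
\[
\bE_x\big[e^{\int_0^\sigma(V-E)};X_\sigma\in D\big]\le C|\Lambda|\eta^{-1}\max_{y\in D}e^{-|\theta(x)-\theta(y)|}.
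\]
\end{lemma}
\begin{proof}
For real $f$ we have $\langle f,e^{\pm\theta}H_\Lambda e^{\mp\theta}f\rangle\le\langle f,(H_\Lambda+\Gamma_\theta)f\rangle$. So $e^{\pm\theta}(E-H_\Lambda)^{-1}e^{\mp\theta}$ has norm at most $1/\eta$. The expectation equals the sum of $(E-H_\Lambda)^{-1}(x,y)$ over edges from $y\in\Lambda$ to $D$.
\end{proof}

\subsection{The ground state transform}
Let $K^{-1}\le\phi\le K$. Let $\bP^\phi_x$ be the law of the walk which jumps from $x$ to $y\sim x$ at rate $\phi(y)/\phi(x)$, with generator $\mathcal L_\phi$ and transition kernel $q_t^\phi$. We have $H(\phi f)=\phi\mathcal L_\phi f+fH\phi$. Hence, for events $\mathcal A$ determined by time $t$,
\begin{equation}\label{eq:doob}
\bE_x\big[e^{\int_0^tV};\mathcal A\big]=\bE^\phi_x\Big[\frac{\phi(x)}{\phi(X_t)}e^{\int_0^tH\phi/\phi};\mathcal A\Big].
\end{equation}

This walk is reversible for the measure $\phi^2$, with conductances $\phi(x)\phi(y)$. Put $k_t(x,y):=q^\phi_t(x,y)/\phi(y)^2$. We use the standard estimates for uniformly elliptic conductances, which follow from \cite{De} after adding loops and changing time by a constant. With constants depending only on $K$ and $d$,
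\begin{gather}
k_t(x,y)\le C(1+t)^{-d/2}e^{-c|x-y|/\sqrt{1+t}},\label{eq:gauss}\\
\bP_x^\phi\Big(\sup_{r\le t}|X_r-x|>m\Big)\le Ce^{-cm/\sqrt{1+t}},\label{eq:exit}
\end{gather}
and, for $1\le t\le t'\le2t$,
\begin{equation}\label{eq:holder}
|k_t(x,y)-k_{t'}(x,y')|\le Ct^{-d/2}\big((1+|y-y'|+\sqrt{t'-t})/\sqrt t\big)^c.
\end{equation}

\begin{lemma}[Stability of the heat kernel]\label{lem:stab}
Let $K^{-1}\le\phi_i\le K$ and $t_i\ge0$. Suppose that, for each fixed $M$, the average of $|\phi_i-1|$ over $B(0,M\sqrt{1+t_i})$ tends to zero. Then
\[
\|q^{\phi_i}_{t_i}(0,\cdot)-p_{t_i}\|_1\to0\qquad\text{and}\qquad\|p_{t_i}(\phi_i-1)\|_1\to0.
\]
\end{lemma}
\begin{proof}
The second limit follows from \eqref{eq:gauss} for $p_t$. For the first, pass to a subsequence. If $t_i$ is bounded, the jump rates converge pointwise and the claim is clear.

Suppose that $t_i\to\infty$. By \eqref{eq:gauss} and \eqref{eq:holder}, the functions $t_i^{d/2}k_{rt_i}(0,\lfloor\sqrt{t_i}y\rfloor)$ of $(r,y)\in(0,\infty)\times\R^d$ converge locally uniformly along a further subsequence. The spectral theorem gives $\|\nabla k_t(0,\cdot)\|_2^2\le Ct^{-1}k_t(0,0)$, so the rescaled gradients are bounded in $L^2$, locally in $r$. The rescaled conductances and speed measure tend to $1$ in $L^2_{\rm loc}$. Testing the equation for $k$ against smooth functions therefore shows that the limit solves the heat equation. By \eqref{eq:gauss}, the limit has mass one and concentrates at the origin as $r\to0$. So it is the Gaussian kernel. The same holds for $p_t$, and \eqref{eq:gauss} turns local convergence into convergence in $L^1$.
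\end{proof}

\subsection{Defects}
Define the length $a$, which is the width of an optimal potential well, and a smoothing time $s$ by
\[
(a,s):=(1,\beta^{-1+3\varepsilon})\ \text{ in case (H)},\qquad(a,s):=(\beta^{-1/2},\beta^{-1-6\varepsilon})\ \text{ in case (L)}.
\]
Here $\varepsilon\in(0,1/100)$ is fixed so small that, for small $\beta$,
\begin{equation}\label{eq:s}
\beta^{2-2\varepsilon}s^{2-d/2}\le\beta^{\mu+\varepsilon}\qquad\text{and}\qquad\beta^{1-\max\{\mu,1\}}s^{1-d/2}=o(1).
\end{equation}
In case (L) this holds for every $\varepsilon$, since $d\ge5$. In case (H) it holds for small $\varepsilon$, since $\gamma<d/2$.

Put $E_0:=\beta^\varepsilon/s$ and $G_0:=(E_0-\Delta)^{-1}$, and let $\kappa$ be an independent exponential time of rate $E_0$. Then $a^2\ll s\ll1/E_0\ll R$. For any fixed $c'>0$, the kernel of $G_0$ has mass at most $e^{-\beta^{-1}}$ beyond distance $c'R$, when $\beta$ is small.

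Let $\xi^>:=\xi\id_{\{|\xi|>\beta^{-\varepsilon}\}}$ and $J_1(x):=\sum_{y\in B(x,R)}|\xi^>(y)|^\gamma$. We define the \emph{main part} $W$ of the potential and its \emph{cost} $J$ as follows.
\begin{itemize}
\item In case (H), $W:=\beta\xi^>$ and $J:=J_1$.
\item In case (L), let $\mathsf Af(x)$ be the average of $f$ over $B(x,b)$, where $b:=\lfloor\beta^{-1/4}\rfloor$. Let $\zeta:=(\mathsf A\xi)\id_{\{|\mathsf A\xi|>\beta^{1/8}\}}$ and $J_2(x):=\sum_{y\in B(x,R)}I(\zeta(y))$. Then $W:=\beta\zeta$ and $J:=\max\{J_1,J_2\}$.
\end{itemize}
The site $x$ is a \emph{defect} if $J(x)>(1-\delta)S\beta^{-\mu}$. This event depends only on the potential in $B(x,2R)$.

\begin{lemma}[Defects are rare]\label{lem:rare}
We have $\PP(W(0)\ne0)\le e^{-\beta^{-c}}$ and, for fixed $\alpha>0$,
\[
\PP(J(0)>\alpha S\beta^{-\mu})\le L^{-\alpha d+o(1)}.
\]
\end{lemma}
\begin{proof}
Fix $r\in(0,1)$. The tail assumptions give $\EE e^{r|\xi^>(0)|^\gamma}\le1+e^{-\beta^{-c}}$, and so $\EE e^{rJ_1(0)}\to1$.

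In case (L), let $m:=|B(0,b)|$. Chernoff's bound gives $\PP(mI(\mathsf A\xi(0))>y)\le2e^{-y}$. If $\zeta(0)\ne0$, then $mI(\zeta(0))\ge c/\beta$ by \eqref{eq:I}. Hence $\EE e^{rmI(\zeta(0))}\le1+e^{-\beta^{-c}}$. Split $B(0,R)$ into its $m$ residue classes modulo $2b+1$. Within each class the variables $\zeta(y)$ are independent, so H\"older's inequality gives $\EE e^{rJ_2(0)}\to1$.

Both claims now follow from Markov's inequality, letting $r\uparrow1$ for the second.
\end{proof}

\begin{lemma}[Bound states occur]\label{lem:occur}
For each $\eta>0$ there is $c_\eta>0$ such that whp $\lambda(B(0,L^{1+2\eta}))\ge c_\eta a^{-2}$.
\end{lemma}
\begin{proof}
By independence of disjoint cubes, it suffices to show that
\[
\PP\big(\lambda(B(0,R))\ge c_\eta a^{-2}\big)\ge L^{-d(1+\eta)}.
\]
Choose a binding $F$ of cost less than $(1+\eta)S$, and a compactly supported $f$ with $\langle f,(\Delta+F)f\rangle>0$. In case (H), require that $V\ge F$ on the support of $f$.

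In case (L), take $f$ smooth. Cover its support by a fine mesh of cubes $Q$, and let $F_Q$ be the mean of $F$ on $Q$. Require that the mean of $\xi$ on each $aQ\cap\Z^d$ be at least $F_Q$. By Cram\'er's theorem and Jensen's inequality, this has probability at least $\exp\{-a^d(\int I(F)+o(1))\}$. We may also require that the mean of $|\xi|$ over the union of the cubes be at most $M$. For $M$ large, independently of the mesh, this removes an event of much smaller probability. If the mesh is fine enough, the test function $f(\cdot/a)$ then gives the claim.
\end{proof}

\subsection{Potentials of bounded cost}
The next three results are deterministic.

\begin{lemma}[Structure of the potential]\label{lem:struct}
Fix $\alpha\in(0,2]$, and let $\xi$ be a field on $\Z^d$ with $\sup J\le\alpha S\beta^{-\mu}$. Put $F:=W\id_{B(x,R)}$. For small $\beta$, uniformly in $\xi$ and $x$:
\begin{enumerate}[(a)]
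\item $\|W\|_\infty\le\|V\|_\infty\le C$, and $\sum_{y\in B(x,R)}|\xi^>(y)|\le C\beta^{-\max\{\mu,1\}}$;
\item $\|F\|_q\le Ca^{d/q-2}$ for all $q$ in a neighbourhood of $d/2$;
\item $\Delta+pF^+\le0$, for each fixed $p>0$ with $p^\mu\alpha<1$;
\item $\bE_x\exp\{p\int_0^\kappa(V-W)\}\le1+o(1)$, for each fixed $p\in\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from the definition of $J$ and from \eqref{eq:I}. In case (H), part (c) is the definition of $S$, and part (d) holds because $|V-W|\le\beta^{1-\varepsilon}=o(E_0)$. Assume (L) from now on, and note that then $\|V\|_\infty=o(1)$.

(c) Take $p_1>p$ with $p_1^{d/2}\alpha<1$, and set $\tilde F(y):=F^+(\lfloor y\rfloor)$ on $\R^d$. The function $\beta^{-1}\tilde F(\cdot/\sqrt{p_1\beta})$ has cost at most $p_1^{d/2}\alpha S<S$, so it does not bind. After rescaling, this says that $\Delta+p_1\tilde F\le0$ on $\R^d$. The multilinear interpolation $\tilde f$ of a lattice function $f$ satisfies $\|\nabla\tilde f\|_2\le\|\nabla f\|_2$ and $\|\tilde f-f(\lfloor\cdot\rfloor)\|_2\le C\|\nabla f\|_2$. Therefore
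\[
\langle f,F^+f\rangle^{1/2}\le\big(p_1^{-1/2}+C\|F\|_\infty^{1/2}\big)\|\nabla f\|_2\le p^{-1/2}\|\nabla f\|_2.
\]

(d) Call a field $Y$ \emph{negligible} if it has the property claimed for $V-W$. By Cauchy--Schwarz, sums of negligible fields are negligible. Since
\begin{equation}\label{eq:khas}
\bE_xe^{\int_0^\kappa|Y|}=\sum_{j\ge0}(G_0|Y|)^j1(x),
\end{equation}
$Y$ is negligible if the function $G_0|Y|$ is uniformly $o(1)$. Now write
\[
V-W=\beta(\mathsf A\xi-\zeta)+\beta(1-\mathsf A)\xi^>+\beta(1-\mathsf A)(\xi-\xi^>).
\]
The first term is at most $\beta^{9/8}=o(E_0)$ in absolute value, so it is negligible.

For the second term, let $m\le J_1(x)\beta^{\varepsilon\gamma}$ be the number of sites in $B(x,R)$ where $\xi^>\ne0$. Use H\"older's inequality, the bound $G_0(x,y)\le C(1+|x-y|)^{2-d}$, and $\gamma>d/2$. This gives
\[
\beta G_0|\xi^>|(x)\le C\beta J_1(x)^{1/\gamma}m^{2/d-1/\gamma}+o(1)\le C\beta^{\varepsilon(2\gamma/d-1)}+o(1)=o(1).
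\]
As $\mathsf A$ commutes with $G_0$, the second term is negligible.

Call the third term $Y$, and put $g:=G_0Y$. Since $\|p_t(\cdot+y)-p_t\|_1\le C|y|/\sqrt t$,
\[
\|g\|_\infty\le Cb\beta^{1-\varepsilon}E_0^{-1/2}\le\beta^{1/5},\qquad\text{so}\qquad\|Yg\|_\infty=o(E_0).
\]
Thus $(E_0-\Delta-pY)(1+pg)=E_0-p^2Yg=(1+o(1))E_0$. Comparison with this positive supersolution gives $\bE_xe^{p\int_0^\kappa Y}\le(1+o(1))(1+pg(x))$.
\end{proof}

\begin{proposition}[Initial estimate]\label{prop:init}
Let $\xi$ be a field without defects, and put $w(x):=\bE_xe^{\int_0^\kappa V}$. Then $(E_0-H)w=E_0$ and
\begin{equation}\label{eq:w}
K^{-1}\le w\le K,\qquad|w-1|\le CG_0|W|+o(1).
\end{equation}
Moreover, for all $x$ and all $r\ge1$,
\begin{equation}\label{eq:flat}
\frac1{|B(x,r)|}\sum_{y\in B(x,r)}|w(y)-1|\le C(a/r)^c+o(1).
\end{equation}
\end{proposition}
\begin{proof}
Fix $x$, let $F$ be as in Lemma~\ref{lem:struct} with $\alpha=1-\delta$, and put $G:=(-\Delta)^{-1}$. We claim that
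\begin{equation}\label{eq:young}
\|G(|F|f)\|_{r'}\le Ca^{d/r'-d/r}\|f\|_r\qquad\text{if }r,r'\in[2,\infty]\text{ and }|1/r-1/r'|\le c.
\end{equation}
To see this, split the kernel of $G$ at distance $a$. Each part has $\ell^m$-norm at most $Ca^{2-d+d/m}$, provided that $1/m$ is slightly above $1-2/d$ for the near part and slightly below it for the far part. Now apply the inequalities of Young and H\"older, and Lemma~\ref{lem:struct}(b) with $1/q=1-1/m+1/r'-1/r$.

By Lemma~\ref{lem:struct}(c), there is $p_0>1$ such that $\mathsf B:=\sqrt{F^+}G\sqrt{F^+}$ has norm at most $1/p_0$ on $\ell^2$. Put $r_*:=2d/(d-2)$. By H\"older's inequality, $\sqrt{F^+}$ maps $\ell^{r_*}$ to $\ell^2$ with norm at most $C$. By Sobolev's inequality, $G\sqrt{F^+}$ maps $\ell^2$ to $\ell^{r_*}$ with norm at most $C$. Hence the operator
\[
(GF^+)^j=G\sqrt{F^+}\,\mathsf B^{j-1}\sqrt{F^+}
\]
has norm at most $Cp_0^{-j}$ on $\ell^{r_*}$. A bounded number of applications of \eqref{eq:young} leads from $\ell^\infty$ to $\ell^{r_*}$ and back, and the powers of $a$ cancel. So $\|(GF^+)^j1\|_\infty\le Cp_0^{-j}$ for all $j$.

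Fix $p\in(1,p_0)$, and then $j$ with $C(p/p_0)^j\le1/4$. Steps of $G_0$ longer than $R/j$ contribute $o(1)$, so $(pG_0W^+)^j1(x)\le1/2$ for every $x$. In the same way, \eqref{eq:young} shows that the function $G_0|W|$ is bounded by $C$. By \eqref{eq:khas},
\[
\bE_xe^{p\int_0^\kappa W^+}\le1+CG_0|W|(x).
\]
H\"older's inequality and Lemma~\ref{lem:struct}(d) now give $w\le(1+o(1))(1+CG_0|W|)$. By Jensen's inequality, Lemma~\ref{lem:struct}(d) also implies $G_0(V-W)=o(1)$, and $\log w\ge G_0V\ge-G_0|W|-o(1)$. This proves \eqref{eq:w}. The equation for $w$ is the Feynman--Kac formula.

For $r\le R/2$, the bound \eqref{eq:flat} follows from \eqref{eq:w} and from \eqref{eq:young} with $f=1$ and a finite $r'$. Larger cubes are covered by cubes of radius $R/2$.
\end{proof}

\begin{lemma}[Cheap bound states are shallow]\label{lem:shallow}
For each $\eta\in(0,1/2)$ there is $\alpha>1$ such that, for small $\beta$, the bound $\sup J\le\alpha S\beta^{-\mu}$ implies $H\le C\eta a^{-2}$.
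\end{lemma}
\begin{proof}
Take $\alpha\in(1,2]$ with $(1-\eta)^\mu\alpha<1$. By Lemma~\ref{lem:struct}(c) and \eqref{eq:ims}, $\Delta+(1-\eta)W^+\le CR^{-2}$. By Lemma~\ref{lem:struct}(b) with $q>d/2$, the Gagliardo--Nirenberg inequality and \eqref{eq:ims}, $\Delta+3W^+\le Ca^{-2}$. By Lemma~\ref{lem:struct}(d), $\Delta+(V-W)/\eta\le E_0$. Add these three bounds with weights $1-2\eta$, $\eta$ and $\eta$.
\end{proof}

\section{The Ground State}\label{sec:ground}
In this section $\xi$ is i.i.d.\ on the torus $\T:=(\Z/N\Z)^d$. We identify functions on $\T$ with periodic functions on $\Z^d$.

\begin{proposition}[Flat ground state]\label{prop:ground}
There are a deterministic $E_\beta$ and a set of \emph{good} configurations on $\T$ such that
\[
\PP(\xi\text{ has no defect but is not good})\le L^{-2d}.
\]
Each good configuration has no defect, and admits a function $\phi$ on $\T$ with
\begin{equation}\label{eq:phi}
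\phi=(1+o(1))w\qquad\text{and}\qquad0\le(E_\beta-H)\phi\le N^{-2}.
\end{equation}
\end{proposition}

Thus $\phi$ also satisfies \eqref{eq:w} and \eqref{eq:flat}, and $H\le E_\beta$. By Lemma~\ref{lem:rare},
\begin{equation}\label{eq:notgood}
\PP(\xi\text{ is not good})\le L^{-d/4+d\delta+o(1)}.
\end{equation}

\begin{proof}
We construct deterministic numbers $E_k$ and $\chi_k$, and decreasing translation invariant events $\cG_k$ of probability at least $1/2$. On $\cG_k$, the top eigenvalue of $H$ will be less than $E_k$, and the function $h_k:=(E_k-H)^{-1}1$ will satisfy
\begin{equation}\label{eq:hyp}
\Big|\frac{h_k}{\chi_kw}-1\Big|\le\omega.
\end{equation}
Here $\omega=o(1)$ does not depend on $k$. It is specified in Step 4. The estimates in Steps 1--3 use only that $\omega\le1/2$.

Let $\cG_0$ be the event that there is no defect, and let $\chi_0:=1/E_0$. Then $\PP(\cG_0)\to1$, and $h_0=\chi_0w$ by Proposition~\ref{prop:init}. Suppose that stage $k$ is complete and that $\chi_0\le\chi_k<N^2$.

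\emph{Step 1: lowering the energy.} Put $E_{k+1}:=E_k-(4K\chi_k)^{-1}$. On $\cG_k$, the matrix $\mathsf M:=(4K\chi_k)^{-1}(E_k-H)^{-1}$ has non-negative entries. Since $\chi_k/(2K)\le h_k\le2K\chi_k$,
\[
h_k/(8K^2)\le\mathsf Mh_k\le h_k/2.
\]
So $E_{k+1}$ is still above the spectrum, and $h_{k+1}=\sum_{j\ge0}\mathsf M^jh_k$. Therefore $v:=h_{k+1}/(\chi_kw)$ satisfies
\begin{equation}\label{eq:v}
\big(1+(8K^2)^{-1}\big)(1-\omega)\le v\le3.
\end{equation}

\emph{Step 2: reduction to local averages.} The equations for $w$ and $h_{k+1}$ give
\[
\mathcal L_wv=(E_{k+1}-E_0+E_0/w)v-1/(\chi_kw).
\]
The top eigenvalue of $H$ is at least $\min(Hw/w)\ge-KE_0$, so $|E_{k+1}|\le KE_0$. Hence $|\mathcal L_wv|\le CE_0$, and $|v-e^{s\mathcal L_w}v|\le CsE_0=o(1)$. Since $s\gg a^2$, the bound \eqref{eq:flat} allows us to apply Lemma~\ref{lem:stab} around every site. Uniformly on $\cG_k$, we obtain
\begin{equation}\label{eq:avg}
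v(x)=Y_x+o(1),\qquad\text{where}\quad Y_x:=\chi_k^{-1}(e^{s\Delta}h_{k+1})(x).
\end{equation}

\emph{Step 3: dependence on the potential.} Apply \eqref{eq:doob} with the function $wv$, which lies between $1/(2K)$ and $3K$. Under this transform, $H-E_{k+1}$ generates a walk killed at rate $1/h_{k+1}\ge cN^{-2}$. Integrate \eqref{eq:gauss} in time and sum over periods. With $|x-y|$ denoting distance on $\T$, this gives $(E_{k+1}-H)^{-1}(x,y)\le C(1+|x-y|)^{2-d}$, and hence
\begin{equation}\label{eq:green}
0\le e^{s\Delta}(E_{k+1}-H)^{-1}(x,y)\le C(\sqrt s+|x-y|)^{2-d}.
\end{equation}

Let $\xi$ and $\xi'$ be any two configurations in $\cG_k$. The resolvent identity reads
\[
h_{k+1}-h'_{k+1}=(E_{k+1}-H)^{-1}(V-V')h'_{k+1}.
\]
By \eqref{eq:v} and \eqref{eq:green},
\[
|Y_x-Y'_x|\le C\sum_y(\sqrt s+|x-y|)^{2-d}|V(y)-V'(y)|.
\]
For $y\in B(x,R)$ we use
\[
|V(y)-V'(y)|\le2\beta^{1-\varepsilon}\id_{\{\xi(y)\ne\xi'(y)\}}+\beta|\xi^>(y)|+\beta|(\xi')^>(y)|.
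\]
The last two terms contribute $o(1)$ in total, by Lemma~\ref{lem:struct}(a) and \eqref{eq:s}. For other $y$ we use $|V|,|V'|\le C$. The result is
\begin{equation}\label{eq:hamming}
|Y_x-Y_x'|\le o(1)+\sum_yc_y\id_{\{\xi(y)\ne\xi'(y)\}},
\end{equation}
where the weights $c_y$ are deterministic. Since $d\ge5$, they satisfy
\[
\sum_yc_y^2\le C\beta^{2-2\varepsilon}s^{2-d/2}+CR^{4-d}\le C\beta^{\mu+\varepsilon}.
\]

\emph{Step 4: concentration.} Under a product measure, if two sets $\mathcal A,\mathcal A'$ are at distance at least $\eta$ in the Hamming metric with weights $c_y$, then
\[
\PP(\mathcal A)\PP(\mathcal A')\le\exp\Big\{-\eta^2\Big/\sum_yc_y^2\Big\}.
\]
This follows from the bounded differences inequality \cite{Mc}, applied to the distance from $\mathcal A$.

Let $m$ be a median of $Y_x$ conditionally on $\cG_k$. By translation invariance, it can be taken independent of $x$. Both $\cG_k\cap\{Y_x\le m\}$ and $\cG_k\cap\{Y_x\ge m\}$ have probability at least $1/4$. Take $\eta=\beta^{\varepsilon/4}$. By \eqref{eq:hamming}, there is $\omega'=o(1)$, independent of $k$ and $\omega$, such that
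\[
\PP(\cG_k\cap\{|Y_x-m|>\omega'\})\le8\exp\{-c\beta^{-\mu-\varepsilon/2}\}.
\]
Define
\[
\cG_{k+1}:=\cG_k\cap\{\max\nolimits_x|Y_x-m|\le\omega'\}\qquad\text{and}\qquad\chi_{k+1}:=m\chi_k.
\]
By \eqref{eq:avg}, on $\cG_{k+1}$ we have $v/m=1+o(1)$, with an error bound independent of $k$ and $\omega$. Take $\omega$ to be this bound. Then \eqref{eq:hyp} holds at stage $k+1$, and \eqref{eq:v} gives $m\ge1+c$.

After at most $C\log N$ stages we reach the first $k$ with $\chi_k\ge N^2$. The total probability removed from $\cG_0$ is at most
\[
CN^d(\log N)\exp\{-c\beta^{-\mu-\varepsilon/2}\}\le L^{-2d},
\]
which also justifies the bound $\PP(\cG_k)\ge1/2$ at every stage. For the final $k$, call the configurations in $\cG_k$ good, and put $E_\beta:=E_k$ and $\phi:=h_k/\chi_k$.
\end{proof}

\begin{remark}\label{rem:edge}
For a good configuration,
\[
\langle\phi f,(E_\beta-H)\phi f\rangle=\sum_{\{x,y\}:\,x\sim y}\phi(x)\phi(y)(f(x)-f(y))^2+O(N^{-2})\|f\|_2^2.
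\]
By the min-max principle, the eigenvalues of $E_\beta-H$ on $\T$ are comparable to those of $-\Delta$, up to $O(N^{-2})$. In this sense $E_\beta$ is the band edge, to exponential accuracy.
\end{remark}

\begin{lemma}[Position of the band edge]\label{lem:E}
$E_\beta\sim g_d\operatorname{Var}(\xi(0))\beta^2$.
\end{lemma}
\begin{proof}
Write $[f]$ for the average of $f$ over $\T$. Let $g$ solve $-\Delta g=V-[V]$ with $[g]=0$. Testing \eqref{eq:phi} against $1+g$ gives
\[
E_\beta[\phi(1+g)]=[Vg\phi]+[V][\phi]+O(N^{-2})(1+[|g|]).
\]
By Fourier analysis, the mean-zero Green's function of $\T$ is bounded in $\ell^2$, and its value at the origin tends to $g_d$. So $[g^4]$ and $[V^4]$ have means $O(\beta^4)$, while $[Vg]$ has mean $(g_d\operatorname{Var}(\xi(0))+o(1))\beta^2$. The variances of $[Vg]$ and $[V]$ are $O(N^{-d})$. Finally $[|\phi-1|^2]=o(1)$ by \eqref{eq:flat}. The claim follows from Cauchy--Schwarz.
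\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
We use \cite[Theorem 1.1]{ASFH} with exponent $1/4$. For a constant $C$ depending only on $d$ and the density, it yields the stated bound, uniformly over a set of energies $E$, if for some $m$ and all these energies
\begin{equation}\label{eq:asfh}
C\beta^{-1/4}m^{2d}\max_{\Lambda\subset B(0,m)}\ \max_{|y|_\infty=m}\EE|(E-H_\Lambda)^{-1}(0,y)|^{1/4}\le\tfrac12.
\end{equation}
Take $m:=\lceil L^{1/8}\rceil$. By \eqref{eq:notgood}, whp $\lambda(B(0,n))\le E_\beta$. This cube contains $c(n/m)^d$ disjoint cubes of radius $m$, so by independence
\[
\PP(\lambda(B(0,m))>E_\beta)\le CL^{-5d/8}.
\]
Let $E\ge E_\beta+1/m$. Off this exceptional event, Lemma~\ref{lem:ct} with $\theta=cm^{-1/2}|\cdot|$ bounds the resolvent entries in \eqref{eq:asfh} by $2me^{-c\sqrt m}$. On the exceptional event, use Cauchy--Schwarz and the a priori bound $\EE|(E-H_\Lambda)^{-1}(0,y)|^{1/2}\le C\beta^{-1/2}$ \cite[Lemma 2.1]{ASFH}. The left side of \eqref{eq:asfh} is therefore at most $L^{d/4-5d/16+o(1)}=o(1)$. The spectral statement is the standard consequence of the fractional moment bound \cite[Section 1]{ASFH}.
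\end{proof}

\section{The Point Process of Bound States}\label{sec:pp}
We return to the i.i.d.\ field on $\Z^d$. In this section and the next, the word `distance' refers to $|\cdot|_\infty$.

\subsection{Constructing the point process}
By Lemmas~\ref{lem:occur} and~\ref{lem:E}, there is $L_1=L^{1+o(1)}$ such that whp
\begin{equation}\label{eq:L1}
\lambda(B(0,L_1))\ge E_\beta+\beta^2.
\end{equation}
Put $L_2:=L_1e^{\sqrt{\log L}}=L^{1+o(1)}$ and $\Omega:=B(0,L_2)$. The cubes of radius $n$ centred on $\lfloor n/2\rfloor\Z^d$ are called \emph{cells}. Every cube $B(x,n/2+1)$ lies in a cell. A configuration on a cell is \emph{good} if its periodic extension is good.

A \emph{centre} is a defect which is lexicographically first among the defects within distance $4R$ of it. Its \emph{core} is $\cC_z:=B(z,6R)$. Whether $z$ is a centre depends only on the potential in $\cC_z$. Let $\cD$ be the set of centres in $\Omega$. Let $\tilde\xi$ be obtained from $\xi$ by replacing its values on all cores with those of an independent copy. With $\omega_d$ the volume of the unit ball, define
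\begin{gather*}
e_z:=\min\big\{1,\max\{\lambda(B(z,3n))-E_\beta,\,L^{-8\delta}\}\big\},\\
\tau^{-d}:=\omega_d\,\EE\big[e_0^{d/2};\,0\text{ is a centre}\big].
\end{gather*}
By Lemma~\ref{lem:rare}, $\tau\ge L^{1-\delta-o(1)}$.

\begin{lemma}[Typical environments]\label{lem:event}
The intersection $\cE$ of \eqref{eq:L1} and the following events holds whp.
\begin{enumerate}[(a)]
\item $|V|\le C$ on $\Omega$, $V(x)\le(\log|x|)^C$ off $\Omega$, and $\lambda(\Omega)\le o(a^{-2})$.
\item No defect lies within distance $L^{1-2\delta}$ of the origin, or within distance $20N$ of the boundary of $\Omega$. No two defects in $\Omega$ are at a distance in $(4R,20N]$. Also $|\cD|\le L^{2d\delta}$.
\item The field $\tilde\xi$ is good on every cell which meets $\Omega$.
\item $W=0$ on $B(0,R)$, and each cube of radius $R$ in $\Omega$ contains a site where $\xi\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
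(a) By Lemma~\ref{lem:rare}, for each fixed $\alpha>1$ the periodic extension of $\xi|_\Omega$ satisfies $\sup J\le\alpha S\beta^{-\mu}$ whp. Apply Lemmas~\ref{lem:struct}(a) and~\ref{lem:shallow}. The bound off $\Omega$ is a union bound, as is (d).

(b) These are first moment bounds from Lemma~\ref{lem:rare}. Defects more than $4R$ apart are independent, so the expected number of forbidden pairs is at most
\begin{equation}\label{eq:pairs}
L^{d+o(1)}N^dL^{-2d(1-\delta)}=L^{-d/4+2d\delta+o(1)}.
\end{equation}

(c) Assume (b). Then each defect in $\Omega$ lies in a core, and a cell which meets $\Omega$ meets at most one core.

If such a cell meets no core, its periodic extension can have defects only within distance $2R$ of the faces. The probability that this happens for some cell is at most $L^{d\delta+o(1)}/N$. So, by Proposition~\ref{prop:ground}, whp all these cells are good.

Now fix $z$ and a cell which meets $\cC_z$. After resampling $\cC_z$, the configuration on this cell is i.i.d., and is independent of the event that $z$ is a centre. By \eqref{eq:notgood}, the expected number of centres in $\Omega$ for which some such configuration is not good is at most $L^{d\delta+o(1)}L^{-d/4+d\delta}=o(1)$.
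\end{proof}

On $\cE$, every $z\in\cD$ satisfies $e_z=o(a^{-2})$ and $\lambda(B(z,3n))\le E_\beta+e_z$. By (c) and \eqref{eq:ims}, for each $\Lambda\subset\Omega$,
\begin{equation}\label{eq:form}
H_\Lambda\le E_\beta+CN^{-2}+\sum_{z\in\cD:\ \cC_z\cap\Lambda\ne\emptyset}e_z\id_{B(z,3n)}.
\end{equation}
The cubes in this sum are disjoint. It follows that, on $\cE$, for $N\le r\le L_2$ and $\eta\ge1/L$,
\begin{equation}\label{eq:force}
\lambda(B(0,r))\ge E_\beta+\eta\qquad\text{implies}\qquad T^*\le Cr/\sqrt\eta.
\end{equation}

\subsection{Proof of parts (a) and (b) of Theorem~\ref{thm:aux}}
Since $\tau\sqrt{e_0}\ge L^{1/2}$, stationarity and lattice point counting give, locally uniformly in $x\ge0$,
\begin{equation}\label{eq:mean}
\EE\,\#\{\text{centres }z:T_z\le x\tau\}=\EE\big[\#\{z:|z|\le x\tau\sqrt{e_0}\};\,0\text{ is a centre}\big]\to x^d.
\end{equation}
In particular $\PP(T^*\le\tau/2)\le2^{-d}+o(1)$. On the other hand, \eqref{eq:L1} and \eqref{eq:force} give $T^*\le CL_1/\beta$ whp. Hence
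\begin{equation}\label{eq:tau}
\tau\le CL_1/\beta=L^{1+o(1)},
\end{equation}
and all the centres counted in \eqref{eq:mean} lie in $\Omega$.

The event $\{z\text{ is a centre},\,T_z\le x\tau\}$ depends only on $B(z,3n)$. We apply the Chen--Stein bound \cite[Theorem 1]{AGG}. It controls the distance from the Poisson law by the sums, over dependent pairs of events, of the product of their probabilities and of their joint probability. Distinct centres are more than $4R$ apart, so both sums are bounded by \eqref{eq:pairs}. Thus $\PP(T^*>x\tau)\to e^{-x^d}$. The rest of (a) holds on $\cE$.

For (b), suppose that the gap fails for $z,z'$ with $r:=e_{z'}/e_z\le1$, and let $z''$ attain $T^*$. Then
\[
|(1-r)\vartheta T_{z''}-T_z+rT_{z'}|\le\eta\tau.
\]
This is a linear constraint on the times of two or three distinct centres. If $z''\ne z$, the coefficient of $T_z$ is $-1$. If $z''=z$, the coefficients are $(1-r)\vartheta-1$ and $r$, and one of them has absolute value at least $c_\vartheta>0$.

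On $\cE$ these centres are more than $20N$ apart. For such tuples of sites, the indicators of being a centre and the energies are independent from site to site. We bound the expected number of such tuples by fixing the energies and summing over positions, as in \eqref{eq:mean}. All the times are at most $A\tau$, and given the others, one of them is confined to an interval of length $C_\vartheta\eta\tau$. The expected number is therefore at most $C_{A,\vartheta}\,\eta+o(1)$. \qed

\section{Completing the Proof}\label{sec:complete}
Fix $A$ and work on $\cE$. Call $z\in\cD$ \emph{active} if $T_z\le A\tau$. By \eqref{eq:tau}, an active centre has $e_z\ge L^{-4\delta-o(1)}$, and so $\lambda(B(z,3n))=E_\beta+e_z$.

\subsection{Ancillary lemmas}

\begin{lemma}[Shape of a bound state]\label{lem:psi}
Let $z$ be active, and let $\psi>0$ be the $\ell^2$-normalised principal eigenfunction in $B(z,3n)$. Then $\max_{\cC_z}\psi\ge cR^{-d}$. Moreover, for $y\in\cC_z$ and $t\ge0$,
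\begin{equation}\label{eq:stay}
e^{tH_{B(z,3n)}}1(y)\ge e^{(E_\beta+e_z)t-CR}.
\end{equation}
\end{lemma}
\begin{proof}
Put $m:=\max_{\cC_z}\psi$ and
\begin{equation}\label{eq:thetaz}
\theta_z(x):=c\sqrt{e_z}\min\{|x-z|_\infty,n\},
\end{equation}
with $c$ so small that $\Gamma_{\theta_z}\le\frac12e_z\id_{B(z,3n)}$. By \eqref{eq:form}, Lemma~\ref{lem:ct} applies in $B(z,3n)\setminus\cC_z$ with $E=E_\beta+e_z$ and $\eta=N^{-2}$. The Feynman--Kac representation of $\psi$ then gives $\psi\le me^{-\sqrt L}$ outside $B(z,n/2)$.

Let $\phi$ be the function \eqref{eq:phi} for $\tilde\xi$ on a cell containing $B(z,n/2+1)$. Then $\psi/\phi$ is $\mathcal L_\phi$-subharmonic in $B(z,n/2)\setminus\cC_z$. By \eqref{eq:gauss}, in this region
\[
\psi(x)\le Cm\,\bP^\phi_x(X\text{ hits }\cC_z)+Cme^{-\sqrt L}\le CmR^d|x-z|^{2-d}.
\]
Since $d\ge5$, it follows that $1=\|\psi\|_2\le CR^dm$.

As $|V|\le C$, the eigenvalue equation shows that neighbouring values of $\psi$ are comparable. So $\psi\ge e^{-CR}$ on $\cC_z$. This gives \eqref{eq:stay}, because $\psi\le1$.
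\end{proof}

The next lemma is part (c) of Theorem~\ref{thm:aux}.

\begin{lemma}[Binding energies]\label{lem:binding}
Whp, every active centre has $e_z\ge R^{-22d}$.
\end{lemma}
\begin{proof}
Let $\mathcal B_z$ be the event that $\lambda(B(z,3R^{3d}))\ge E_\beta+R^{-5d}$. We first show that, for small $\beta$,
\begin{equation}\label{eq:B}
\PP(\mathcal B_0)\le(R^{9d}/\tau)^d.
\end{equation}
Suppose this fails along a sequence. The cube $B(0,R^{-5d}\tau)$ contains $c(R^{-8d}\tau)^d$ disjoint cubes of radius $3R^{3d}$, so whp one of the corresponding events occurs. Then \eqref{eq:force} gives $T^*=o(\tau)$, which contradicts part (a).

Choose $c_1>0$ with $\PP(\xi(0)\ge2c_1)>0$. Suppose that $z$ is active and $e_z<R^{-22d}$. We show that changing a single value of $\xi$ produces $\mathcal B_z$.

Put $Q:=B(z,20R)$, and let $y$ maximise $\psi$ among the sites of $Q$ where $\xi\le c_1$. By Lemma~\ref{lem:E}, $E_\beta+e_z\le c_1\beta$. So, on $Q$,
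\[
-\Delta\psi=(V-E_\beta-e_z)\psi\ge-C\psi(y).
\]
With $\sigma_Q$ the exit time, the function $x\mapsto\psi(x)+C\psi(y)\bE_x\sigma_Q$ is therefore non-negative and superharmonic in $Q$. At a site of $\cC_z$ where $\xi\le0$, it is at most $CR^2\psi(y)$. From such a site, the walk hits any given point of $\cC_z$ before $\sigma_Q$ with probability at least $cR^{2-d}$. By Lemma~\ref{lem:psi}, it follows that $\psi(y)\ge cR^{-2d}$.

Now raise $\xi(y)$ to $2c_1$. This increases $\lambda(B(z,3n))$ by at least $c_1\beta\psi(y)^2\ge2R^{-5d}$. By \eqref{eq:ims}, the intersection of $B(z,3n)$ with some cube of radius $R^{3d}$ then has top eigenvalue at least $E_\beta+R^{-5d}$. By \eqref{eq:form}, this cube meets $Q$. So the modified field belongs to $\mathcal B_z$.

For fixed $z$ and $y$, the event that the modified field belongs to $\mathcal B_z$ is independent of $\xi(y)$. As $\mathcal B_z$ is increasing, this event has probability at most $\PP(\mathcal B_0)/\PP(\xi(0)\ge2c_1)$. Sum over $|z|\le AR^{-11d}\tau$ and $y\in B(z,20R)$. By \eqref{eq:B}, the total is at most $CA^dR^{d-2d^2}=o(1)$.
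\end{proof}

\subsection{Proof of part (d) of Theorem~\ref{thm:aux}}
Rank the centres in $\cD$ by $e_z$, breaking ties in any fixed way. Let $\Omega_z$ be $\Omega$ without the cores of the centres ranked above $z$. In the formula
\[
u(t,x)=\bE_0\big[e^{\int_0^tV};X_t=x\big],
\]
let $u_z$ be the contribution of the paths which stay in $\Omega_z$ and visit $\cC_z$. These classes of paths are disjoint. Let $u_\circ$ be the remainder, which comes from the paths that leave $\Omega$ or visit no core. Throughout, $t\le A\tau$, so that $t\le L^{1+o(1)}=o(N^2)$.

\medskip\noindent\emph{Proof of (i).}
Consider the paths whose maximal distance from the origin is $m>L_2$. By \eqref{eq:tau} and Lemma~\ref{lem:event}(a), their weight is at most $e^{t(\log m)^C}\le e^m$. They make at least $m$ jumps, which has probability at most $(Ct/m)^m\le e^{-3m}$. So the paths leaving $\Omega$ contribute $o(1)$.

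Next consider the paths which stay in $\Omega$, avoid all cores, and leave $B(0,n/2)$. Apply Lemma~\ref{lem:ct} in $B(0,n/2)$ with $E=E_\beta+1/L$ and $\theta=cL^{-1/2}|\cdot|$. After the exit time, use \eqref{eq:form} on the complement of the cores. The contribution of these paths is at most
\[
L^C\exp\{E_\beta t+t/L-cL^{1/4}\}=o(e^{E_\beta t}).
\]

The remaining paths stay in $B(0,n/2)$. Let $\phi$ belong to the cell $B(0,n)$, which meets no core. By \eqref{eq:doob}, \eqref{eq:phi} and \eqref{eq:exit},
\[
\Big\|e^{-E_\beta t}u_\circ(t,\cdot)-\frac{\phi(0)}{\phi}\,q_t^\phi(0,\cdot)\Big\|_1=o(1).
\]
Since $W=0$ on $B(0,R)$, \eqref{eq:w} gives $\phi=1+o(1)$ on $B(0,R/2)$. Together with \eqref{eq:flat}, this shows that the average of $|\phi-1|$ over $B(0,r)$ is $o(1)$ uniformly in $r$. Lemma~\ref{lem:stab} now gives (i), uniformly in $t$.

\medskip\noindent\emph{Proof of (ii).}
We use a radial weight which is constant near every centre. Let $\Sigma:=\{0\}\cup\{|z'|:z'\in\cD\}$, and define $f$ by $f(0):=0$ and
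\[
f'(r):=\min\big\{1,(\operatorname{dist}(r,\Sigma)/n-5d)^+\big\}.
\]
Then $f(r)\ge r-CNL^{2d\delta}$. Put $\theta(x):=\sqrt{e_z}f(|x|)$. Its gradient has norm at most $\sqrt{e_z}=o(1)$, and its second derivatives are $O(\sqrt{e_z}/n)$. So $\Gamma_\theta\le(1+o(1))e_z$. Moreover, $\Gamma_\theta$ vanishes on every $B(z',3n)$.

All cores in $\Omega_z$ have $e_{z'}\le e_z$. By \eqref{eq:form},
\[
H_{\Omega_z}+\Gamma_\theta\le E-N^{-2}\qquad\text{for some }E=E_\beta+(1+o(1))e_z.
\]
Apply Lemma~\ref{lem:ct} in $\Omega_z\setminus\cC_z$ until the path hits $\cC_z$, and the bound $H_{\Omega_z}\le E$ afterwards. Since $|z|\ge L^{1-2\delta}$, we obtain
\[
\|u_z(t,\cdot)\|_1\le L^C\exp\{Et-(1-o(1))\sqrt{e_z}|z|\}.
\]
This is (ii), because $\sqrt{e_z}|z|=e_zT_z\ge L^{1-6\delta}$.

\medskip\noindent\emph{Proof of (iii).}
We send the path straight to $z$ in time $T_z/2$. Fix a large $M$, and put
\[
k:=\lceil e_zT_z/(2M^2)\rceil,\qquad r:=T_z/(2k)\sim M^2/e_z.
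\]
Then $a^2\ll r\le L^{9\delta}$. Let $D_j$ be the Euclidean ball of radius $\sqrt r$ around $jz/k$. The centres of consecutive balls are $(2+o(1))M\sqrt r$ apart.

Suppose that $jz/k$ is at distance more than $2N$ from $\cD$, and let $x\in D_j$. Then $B(x,n/2)$ lies in a good cell which meets no core. Combine \eqref{eq:doob}, \eqref{eq:exit}, \eqref{eq:flat}, Lemma~\ref{lem:stab} and the central limit theorem for $p_r$. For small $\beta$, they give
\[
\bE_x\big[e^{\int_0^rV};X_r\in D_{j+1}\big]\ge\exp\{E_\beta r-M^2-CM\}.
\]
There are at most $CNL^{2d\delta}$ other steps, including the last. Since $|V|\le C$, each of them has weight at least $e^{-Cr}$, even if its endpoint is prescribed. Their total cost in the exponent is at most $CNL^{2d\delta+9\delta}=o(e_zT_z)$. Hence
\[
\log u(T_z/2,z)\ge E_\beta T_z/2-(1+C/M+o(1))e_zT_z/2.
\]
Use \eqref{eq:stay} for the remaining time $t-T_z/2$. Since $M$ is arbitrary, (iii) follows.

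\medskip\noindent\emph{Proof of (iv).}
Put $E:=E_\beta+e_z+CN^{-2}$ with $C$ large. By \eqref{eq:form}, we have $H_{\Omega_z}\le E$, and Lemma~\ref{lem:ct} applies in $\Omega_z\setminus\cC_z$ with the weight \eqref{eq:thetaz} and $\eta=N^{-2}$.

Let $y\in\cC_z$ and $x\notin B(z,R^2e_z^{-1/2})$, and note that $R^2e_z^{-1/2}\le n$. Start the walk from $x$ and stop it when it hits $\cC_z$. For $0\le r\le t$, this gives
\[
e^{rH_{\Omega_z}}(y,x)=e^{rH_{\Omega_z}}(x,y)\le L^Ce^{Er-cR^2}.
\]
Sum over $x$ and compare with \eqref{eq:stay}. Since $t=o(N^2)$ and $\log L=o(R)$,
\[
\sum_{x\notin B(z,R^2e_z^{-1/2})}e^{rH_{\Omega_z}}(y,x)\le e^{-R}\,e^{rH_{\Omega_z}}1(y).
\]
Part (iv) follows from the strong Markov property at the first visit to $\cC_z$. This completes the proof of Theorem~\ref{thm:aux}. \qed

\end{document}
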